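\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{assumption}[theorem]{Assumption}
\DeclareMathOperator{\lcp}{lcp}
\DeclareMathOperator{\depth}{depth}
\newcommand{\lo}{\mathit{lo}}
\newcommand{\hi}{\mathit{hi}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Deterministic Fully-Dynamic Dictionaries with $O(\log\log n)$ Time per Operation for Every Word Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hash tables store $n$ keys of $w$ bits in $O(n)$ words and perform insertions, deletions and lookups in constant time, but they need randomness. Without randomness, the best bound that holds for all $w$ has been $O(\sqrt{\log n/\log\log n})$ time per operation. We give two constructions:
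\begin{enumerate}
\item A deterministic linear-space dictionary with $O(\log\log n)$ worst-case lookup time and $O(\log\log n)$ amortized update time, for every word length. This is an exponential improvement, and it matches the amortized lower bound of Hu, Kuszmaul, Kuszmaul and Liang. The deterministic amortized complexity of the dictionary problem, as a function of $n$, is therefore $\Theta(\log\log n)$.
\item A deterministic index that finds the longest common prefix of a query with a growing set of words, each cut into $r$ fields, in $O(\log r+\log\log n)$ time. It spends $w^{O(1)}$ time and space per word and is the main component of the dictionary.
\end{enumerate}
\end{abstract}

\section{Introduction}
We study how fast a dictionary can be if it may not use randomness. A \emph{dictionary} stores $n$ keys, each with a value, and a \emph{lookup} returns the value of a given key or reports that the key is absent. Keys and values are machine words of $w$ bits. An \emph{incremental} dictionary accepts insertions, and a \emph{fully-dynamic} one accepts deletions too. Linear space means $O(n)$ words.

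With randomness, linear space and constant time per operation are possible~\cite{DKM}. The deterministic question is the first problem on Thorup's list in memory of P\u{a}tra\c{s}cu~\cite{Tho}. It was recently almost settled for keys of $O(\log n)$ bits. Yingchareonthawornchai and Zuzic~\cite{YZ} ruled out constant time. Hu, Kuszmaul, Kuszmaul and Liang~\cite{HKKL} then proved an amortized lower bound of $\Omega(\log\log n)$ and, for $w=\Theta(\log n)$, an upper bound of $(\log\log n)^{1+o(1)}$.

For longer keys an exponential gap remained. A randomized dictionary can begin by hashing its keys to $O(\log n)$ bits. A deterministic one cannot, because the next keys may all collide under the function it picked. To our knowledge, the best bound that is independent of $w$ is the $O(\sqrt{\log n/\log\log n})$ of exponential search trees~\cite{AT}, even with amortization. These trees also find predecessors, and for that problem their bound is optimal~\cite{BF}. In this paper we close the gap.

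\subsection{Our Contributions}
\paragraph{Fully-Dynamic Dictionary.} Our main result is the following. Here $n$ is the current number of keys, and the hidden constants do not depend on $w$.

\begin{theorem}\label{thm:main}
For every word length $w$ there is a deterministic fully-dynamic dictionary for $w$-bit keys such that: (1)~A lookup takes $O(\log\log n)$ time in the worst case. (2)~An insertion or deletion takes $O(\log\log n)$ amortized time. (3)~The space is $O(n)$ words.
\end{theorem}

By~\cite[Appendix~B]{HKKL}, every deterministic dictionary for up to $n$ keys from a universe of size $n^2$, in $O(n)$ words of $\Theta(\log n)$ bits, makes $\Omega(n\log\log n)$ probes on some sequence of $2n$ insertions and lookups. So no bound in terms of $n$ alone can improve on Theorem~\ref{thm:main}. We do not claim optimality for each separate $w$. For example, constant time is possible when $w=n^{\Omega(1)}$~\cite{PT}.

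\paragraph{Structures with Slow Insertions.} We first build incremental structures that may spend polynomially many steps in $w$, or more, on each key. Such a structure has a \emph{capacity} $n$, which bounds the number of insertions, and a \emph{budget} $B=2^b$, where $b$ is an integer and $\log w\le b\le w$. Its \emph{height} is
\[
k=\max\{2,\lceil(\log n)/b\rceil\}.
\]
Its \emph{cost} is a common bound on its space and on the total time for initialization and all insertions.

\begin{theorem}\label{thm:dict}
There are absolute constants $\alpha,\beta$ such that, for every capacity $n$ and budget $B$, there is a deterministic incremental dictionary for $w$-bit keys with lookup time at most $\alpha\log k$ and cost at most $nB^{\beta}$.
\end{theorem}

An \emph{index} stores words that are cut into $r$ fields of equal length. Given a query word, it finds a stored word that agrees with it on as many leading fields as possible.

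\begin{theorem}\label{thm:index}
For every capacity $n$, budget $B$ and number of fields $r$, there is a deterministic incremental index with query time $O(\log r+\log k)$ and cost $nB^{O(1)}$.
\end{theorem}

\subsection{Our Model}
\paragraph{Word RAM.} Arithmetic (including multiplication and division), shifts, comparisons and Boolean operations on $O(1)$ words take constant time. So does finding the most significant bit, given $O(1)$ constants that depend only on $w$~\cite{FW}. By simulating longer words, we assume that $w$ is a sufficiently large power of two and that the memory we use is addressable. In particular, capacities are at most $2^w$ and heights are at most $w$.

\paragraph{Space.} Space means the largest address used, so an array counts in full even if it is almost empty. An array can be created or cleared in constant time by the standard technique for uninitialized memory~\cite[Exercise~2.12]{AHU}.

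\paragraph{Worst Case vs.\ Amortized.} All our query bounds hold in the worst case, and all our update bounds are amortized. The upper bounds of~\cite{AT,HKKL} hold in the worst case for updates as well. We leave open whether Theorem~\ref{thm:main} can be deamortized.

\subsection{Main Ideas and Techniques}
\subsubsection{Relevant Techniques and Issues}
\paragraph{Levels and Fingerprints.} The logarithmic method~\cite{BS} divides the keys by age into static levels, each with its own perfect hash function. Pagh~\cite{Pagh} and Hu et al.~\cite{HKKL} avoid searching all levels by concatenating the hash values of a key and making one longest-prefix query. Two obstacles remain. That query must be answered in $O(\log\log n)$ time, and every key is rehashed $\Omega(\log n)$ times.

\paragraph{Popular Prefixes.} Hu et al.\ classify prefixes by the number of keys that share them. Popular prefixes are few, so they can be kept in dictionaries with a large budget and fast lookups. Their search follows popular prefixes tentatively and periodically rechecks its decisions in slower dictionaries, which are built by induction. We use this framework. In their version, factors of $(\log\log n)^{o(1)}$ are lost because the search may go wrong many times and at many scales.

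\subsubsection{Our Techniques}
\paragraph{Two Binary Searches for the Price of One.} With a very large amount of space, we can search over levels and over prefix lengths at the same time. The undecided pairs are kept within two rectangles, which gives time $O(\log r+\log k)$ in place of the product.

\paragraph{Classes of Growing Width.} If a subtree holds $n^{1/K}$ of the $n$ keys, then $\sqrt n$ words are already a very large amount of space for it. One search of the above kind then leads to a subtree with $n^{1/K^{1+\eps}}$ keys. Consequently the tentative search goes wrong at most once per scale, and both the wasted work and the rechecks form geometric series. This gives the optimal query time in space about $n^{3/2}$.

\paragraph{Splitting on a Schedule.} To reach near-linear space, we cut the keys into cells and split large cells more often than small ones. A large cell then consists mostly of very recent keys. There are so few of these that every cell can afford the superlinear structure.

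\paragraph{Rehashing Many Keys at Once.} We store a small fraction of the keys in the index of Theorem~\ref{thm:index}, with $r\approx\log^6n$. A query to it replaces a key by a short name and a single field. About $r$ shortened keys fit in a word, so all their rehashing takes constant amortized time per key. Shortening keys in order to pack them is a standard step in integer sorting~\cite{AHNR}. Our fingerprint scheme is arranged so that a rebuild never changes the index of fingerprints.

\subsection{Related Work}
\paragraph{Dictionaries.} A static set admits linear space and constant lookup time~\cite{FKS}, with deterministic construction in $O(n\log n)$ time~\cite{HMP}. For dynamic sets and arbitrary $w$, Hagerup, Miltersen and Pagh~\cite{HMP} obtain lookup time $O(t)$ with insertion time $O(n^{1/t})$ for constant $t$. Pagh~\cite{Pagh} obtains lookup time $(\log\log n)^{O(1)}$ with update time $(\log n)^{O(1)}$.

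\paragraph{Ordered Sets.} Dynamic fusion trees take $O(1+\log n/\log w)$ time per operation~\cite{PT}. Exponential search trees also achieve $O(\log\log n\cdot\log w/\log\log w)$~\cite{AT}. For $\log w=\sqrt{\log n}$, both bounds are of order $\sqrt{\log n}$.

\subsection{Paper Organization}
Section~\ref{sec:prelim} collects definitions and tools, and Section~\ref{sec:reduce} reduces dictionaries to indexes. Sections~\ref{sec:wide}--\ref{sec:compact} build three indexes of decreasing size and prove Theorems~\ref{thm:dict} and~\ref{thm:index}. Sections~\ref{sec:short} and~\ref{sec:long} make the updates fast and prove Theorem~\ref{thm:main}. The tools are proved in Appendix~\ref{sec:tools}.

\section{Preliminaries}\label{sec:prelim}
\paragraph{Notation.} Logarithms are binary. A \emph{string} consists of $r$ fields of $f$ bits, where $rf\le w$ and the first field is the most significant. We write $x[i]$ for the prefix of $x$ with $i$ fields. Let $\lcp(x,y)$ be the number of leading fields on which $x$ and $y$ agree, and let $\lcp(x,S)=\max_{y\in S}\lcp(x,y)$, or $0$ if $S$ is empty. An index for $S$ returns $\lcp(x,S)$ and, if this is positive, a \emph{witness} $y\in S$ that attains it. It ignores repeated insertions of a string. Note that the predecessor or the successor of $x$ in $S$ is a witness.

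\subsection{Tries, Cells and Levels}
\paragraph{Tries.} A \emph{trie} for $S$ has a node for each prefix of a string in $S$. We identify a node $v$ with its prefix and write $|v|$ for its number of fields. A node stores one string that extends it, and its \emph{weight}, which is the number of strings in $S$ that extend it. Every string points to its $r+1$ nodes. A \emph{child query} takes $x$ and the node $x[i]$ and returns the node $x[i+1]$ if it exists.

\paragraph{Cells.} Let $Z\subseteq S$ be a set of \emph{splitters}. The \emph{address} of a string $x\notin Z$ is $x[\lcp(x,Z)+1]$. A \emph{cell} consists of all strings in $S\setminus Z$ with a given address. To \emph{split} a cell is to add its median to $Z$.

\begin{claim}\label{cl:split}
Splitting a cell of size $m$ replaces it by cells of size at most $m/2$, whose addresses properly extend the old address. No other cell changes.
\end{claim}
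\begin{proof}
Let $z$ be the median. The address of $x$ changes exactly when it is a prefix of $z$, that is, when $x$ and $z$ had the same address. A new cell consists of the strings that extend a prefix which $z$ does not extend. It therefore lies entirely on one side of $z$.
\end{proof}

\paragraph{Levels.} We use the logarithmic method~\cite{BS} with base $\rho$ and levels $1,\dots,h$, where level $1$ is the oldest. Items arrive in at most $\rho^h$ batches. When batch $m$ arrives, let $j\ge1$ be the least index such that $\rho^{h-j}$ divides $m$. We \emph{rebuild} level $j$ from the batch and from levels $j,\dots,h$, which leaves levels $j+1,\dots,h$ empty. Level $j$ holds at most $\rho^{h-j+1}$ batches and is rebuilt at most once per $\rho^{h-j}$ batches. Hence the first $m$ batches cause rebuilds whose total size is at most $m\rho h$ batches.

\subsection{Tools}
We rely on two published data structures. Both are deterministic and can store a value with each key.

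\begin{fact}[\cite{PT}]\label{fact:fusion}
A dynamic fusion tree stores $m$ words in $O(m)$ space. It supports insertion, deletion, predecessor, successor, rank and select in $O(1+\log m/\log w)$ time.
\end{fact}

\begin{fact}[\cite{HMP}]\label{fact:hmp}
For $m$ keys of $O(\log m)$ bits, a static dictionary with constant lookup time and $O(m)$ space can be built in $O(m\log m)$ time.
\end{fact}

The next two claims are routine. Hashing modulo primes goes back at least to~\cite{FKS}.

\begin{claim}\label{cl:mod}
Let $B$ be a budget and let $k$ be the height for capacity $m$.
\begin{enumerate}
\item Given $m$ distinct words, one can find in time $mB^{O(1)}$ an integer $M\le B^{8k}$ modulo which they are distinct.
\item A static dictionary for $m$ words with constant lookup time can be built in time and space $mB^{O(1)}$.
\item There is an incremental dictionary of capacity $m$ with lookup time $O(k)$ and cost $mB^{O(1)}$.
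\end{enumerate}
\end{claim}

\begin{claim}\label{cl:word}
\leavevmode
\begin{enumerate}
\item Let $X<2^f$, $M\le2^g$ and $e=f+2g$. Define $\varphi_M(X)=\lfloor2^g(X\bmod M)/M\rfloor$. This number determines $X\bmod M$. It occupies bits $e-g,\dots,e-1$ of the product $X\lceil2^e/M\rceil$, which is less than $2^{f+e}$.
\item Suppose that $R$ numbers of $g$ bits are stored in $O(1)$ words at spacing $f>Rg$. They can be moved to spacing $g$ in constant time.
\end{enumerate}
\end{claim}

A bound of the following form is due to Gao et al.~\cite{Gao}. We prove the version that we need.

\begin{claim}\label{cl:max}
The maximum of unknown integers $a_1,\dots,a_q\in[0,2^L)$ can be found with $O(q+L)$ time and tests of the form ``$a_t\ge i$?''. If the maximum is positive, some successful test has $i$ equal to it.
\end{claim}

\section{Reduction: Dictionaries Based on Indexes}\label{sec:reduce}
The following scheme is a variant of those in~\cite{Pagh,HKKL}. As with the adaptive fingerprints of~\cite{Bender,BE}, an insertion lengthens the relevant part of the fingerprint of at most one other key. We apply the scheme twice, with different hash functions.

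\paragraph{Structure.} The parameters are a capacity $n$, a buffer size $\Delta$, and $\rho,h$ with $\rho^h\ge n$. Keys are stored with their values in a buffer and in $h$ levels with base $\rho$. A key may have copies in several places. Level $j$ has a hash function $H_j$ that is injective on it, and a \emph{stamp} $\tau_j$, initially $0$. It also has a \emph{retriever}, which finds the key of the level with a given hash value, if there is one. The \emph{fingerprint} of $x$ is the string of $h$ fields
\[
\sigma(x)=\bigl((\tau_1,H_1(x)),\dots,(\tau_h,H_h(x))\bigr),
\]
formed with the current stamps and functions. An index holds a set $F$ of fingerprints. Its members are never removed or updated. Let $\depth(x)=\lcp(\sigma(x),F)$.

\begin{invariant}\label{inv:depth}
Every key in the buffer has depth $h$. Every inserted key $x$ is in the buffer or in level $\depth(x)+1$.
\end{invariant}

\paragraph{Functionality.} A lookup of $x$ searches the buffer and, if $\depth(x)<h$, asks the retriever of level $\depth(x)+1$. To insert a new key $y$, let $p=\depth(y)$ and proceed as follows.
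\begin{enumerate}
\item If $p<h$, use the retriever to check whether level $p+1$ holds a key $z$ with $\sigma(z)[p+1]=\sigma(y)[p+1]$.
\item Add $y$ to the buffer and $\sigma(y)$ to $F$. If $z$ exists, do the same for $z$.
\item If the buffer has at least $\Delta$ keys, empty it into the levels as one batch. The rebuilt level $j$ discards duplicate copies and gets a new hash function and retriever. Its stamp becomes the number of the batch.
\end{enumerate}

\begin{lemma}\label{lem:reduce}
The scheme maintains Invariant~\ref{inv:depth}. Apart from rebuilds, an operation makes $O(1)$ fingerprint evaluations, index operations, buffer operations and retrievals. Moreover, $|F|\le2n$, and the rebuilds have total size $O(n\rho h)$.
\end{lemma}
\begin{proof}
Every new prefix that Step~2 creates in $F$ extends $\sigma(y)[p+1]$. So if the depth of an earlier key $x$ changes, then $\sigma(x)[p+1]=\sigma(y)[p+1]$, and $x$ had depth $p<h$. By the invariant, $x$ is in level $p+1$. Since $H_{p+1}$ is injective there, $x=z$. After the step, both $y$ and $z$ are in the buffer and have depth $h$.

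Suppose that Step~3 rebuilds level $j$. The first $j-1$ fields of every fingerprint are unchanged, and no member of $F$ has the new stamp in field $j$. A key of depth at most $j-2$ therefore keeps its depth, and its level is untouched. Any other key was in the buffer or in one of the levels $j,\dots,h$. It is now in level $j$ and has depth exactly $j-1$.

Finally, at most $2n$ copies enter the buffer. There are at most $\min\{n,2n/\Delta\}$ batches, each with at most $\Delta+1$ keys.
\end{proof}

\section{The Wide Index}\label{sec:wide}
Our first index has the desired time bounds but uses far too much space.

\begin{lemma}\label{lem:wide}
There is an index for strings of $r$ fields, with budget $B$ and height $k$, such that: (1)~A query takes $O(\log r+\log k)$ time. (2)~For every $m\ge1$, initialization and the first $m$ insertions take $mB^{O(1)}$ time. (3)~The space is $B^{O(k^4)}$.
\end{lemma}

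We assume that $r\le k$ until the end of Section~\ref{sec:wideproof}.

\subsection{Structure}
The strings are kept in $k$ levels with base $B$, and each string is a batch. Level $j$ has a modulus $M_j$ under which all distinct field values in the level remain distinct. There are at most $B^{k+1}$ such values, so Claim~\ref{cl:mod} gives $M_j\le B^{8(k+1)}$. An empty level has $M_j=1$. Let $Q_j=M_1\cdots M_j$ and $g=8k(k+1)b$, so that $Q_j\le2^g$.

The \emph{$j$-label} of a field $a$ is $a$ itself if $f\le(k+1)g$, and $\varphi_{Q_j}(a)$ otherwise. In both cases, fields with equal $j$-labels are congruent modulo each of $M_1,\dots,M_j$. The concatenated $j$-labels of a string have $O(k^4b)$ bits, and they can be computed in constant time. Indeed, in the second case the products in Claim~\ref{cl:word}(1) have at most $4f$ bits. One multiplication thus handles every fourth field, and Claim~\ref{cl:word}(2) gathers the results.

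For $j\le k$ and $i\le r$ there is an array $T_{j,i}$, addressed by the $j$-labels of the first $i$ fields. An entry is occupied exactly when it is addressed by some string $y$ in levels $j,\dots,k$. For one such $y$, the entry points to a fusion tree that holds one \emph{candidate} from each nonempty level $j'\le j$. The candidate is a string of level $j'$ that is congruent to $y$ modulo $M_{j'}$ in as many leading fields as possible.

\subsection{Functionality}
\paragraph{Insertions.} Suppose that inserting $y$ rebuilds level $j$. We choose $M_j$ and sort the level by its strings of residues. We clear the arrays $T_{j',i}$ with $j'\ge j$ and fill the arrays $T_{j,i}$ from level $j$. We also enter $y$ in the arrays $T_{j',i}$ with $j'<j$. Candidates are found by binary search in the sorted levels. They stay valid, because $T_{j',i}$ is cleared whenever one of the levels $1,\dots,j'$ changes.

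\paragraph{Queries.} Fix a query $x$, and let $a_j$ be its $\lcp$ with level $j$. To \emph{probe} $(j,i)$ is to read the entry of $T_{j,i}$ that $x$ addresses. The first claim is a form of blind trie search~\cite{AFK}.

\begin{claim}\label{cl:probe}
In constant time, a probe of $(j,i)$ either certifies that $a_{j'}<i$ for all $j'\ge j$, or returns $\min\{i,\max_{j'\le j}a_{j'}\}$. A positive value comes with a stored string that shares that many leading fields with $x$.
\end{claim}
\begin{proof}
A string that shares $i$ leading fields with $x$ addresses the same entry. So an empty entry gives the first outcome. Otherwise, let $y$ be the string for which the entry was made. Let $j'\le j$ be a nonempty level with candidate $z'$, let $z$ attain $a_{j'}$, and put $a=\min\{i,a_{j'}\}$. The first $a$ fields of $z$ equal those of $x$, so they are congruent to those of $y$ modulo $M_{j'}$. By the choice of $z'$, its first $a$ fields are congruent to those of $y$, and hence to those of $z$. Congruent fields in level $j'$ are equal, so $\lcp(x,z')\ge a$. It remains to find the best of at most $k\le w$ candidates, which takes constant time by Fact~\ref{fact:fusion}.
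\end{proof}

\begin{claim}\label{cl:stairs}
The value $\max_ja_j$ and a witness can be found in $O(\log k)$ time.
\end{claim}
\begin{proof}
Consider the grid with columns $1\le j\le k$ and rows $1\le i\le r$. Let $\lo$ be the largest value returned so far, initially $0$. We maintain a region that contains every $(j,i)$ with $\lo<i\le a_j$. When the region is empty, $\lo$ is the answer. A probe of $(j,i)$ lets us delete one of three sets:
\begin{itemize}
\item the quadrant of points $(j',i')$ with $j'\ge j$ and $i'\ge i$, if the entry is empty;
\item all rows up to $i$, if the probe returns $i$;
\item all columns up to $j$, if it returns a smaller value.
\end{itemize}

The region is a union of at most two rectangles with a common lower left corner. Deleting rows or columns moves this corner, and we give coordinates relative to it. A step takes the rectangle of larger area, say of width $u$ and height $v$, and probes $(\lceil u/2\rceil,\lceil v/2\rceil)$. This replaces it by at most two rectangles, each with at most half of its area. We discard any rectangle that is empty or is contained in another.

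If three rectangles remain, they have widths $u_1<u_2<u_3$ and heights $v_1>v_2>v_3$. The step then also probes $(u_1+1,v_3+1)$. Deleting columns removes the first rectangle, and deleting rows removes the third. Deleting the quadrant leaves only points of the second rectangle that lie in the other two. In every case at most two rectangles remain.

Any two consecutive steps halve the largest area, which is initially at most $k^2$.
\end{proof}

\subsection{Analysis: Proof of Lemma~\ref{lem:wide}}\label{sec:wideproof}
Let $r\le k$. Claim~\ref{cl:stairs} gives~(1). The first $m$ insertions cause rebuilds of total size at most $mBk$, at $B^{O(1)}$ time per string, which gives~(2). The arrays dominate the space, which gives~(3).

For larger $r$, let $e=\lceil\log r/\log k\rceil$. For $1\le d\le e$ and every stored prefix $u$ whose length is a multiple of $k^d$, we keep one structure as above. From each string that extends $u$, it receives the next $k$ blocks of $k^{d-1}$ fields, or as many complete blocks as exist. It treats each block as one field. Every string points to the structures of its prefixes.

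A query goes through $d=e,\dots,1$. Each stage determines the common prefix to the next finer block length, and the latest witness points to the next structure. The time is $O(e\log k)=O(\log r+\log k)$. An insertion finds its existing structures by a query and creates the missing ones. It touches $B^{O(1)}$ structures, so (2) and (3) still hold.\qed

\section{The Cell Index}\label{sec:cell}
This section and the next form one step of an induction on the height. We fix a capacity $n$, a budget $B$, the resulting height $k$, and a number of fields $r$. Let $L$ be the least power of two with $2^L>\max\{r,k\}$.

\begin{assumption}\label{ass}
The numbers $\alpha,\beta,\beta',E\ge1$ and $\gamma\in(0,1)$ satisfy the following.
\begin{enumerate}
\item Theorem~\ref{thm:dict} holds with constants $\alpha,\beta$ for all heights up to $2^{2\gamma L}$.
\item For every capacity $m\le2n$ there is a trie of cost $mB^{\beta'}$ that answers child queries in time $E$.
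\end{enumerate}
\end{assumption}

\begin{lemma}\label{lem:cell}
Under Assumption~\ref{ass}, for every power of two $\mu\le2n$ there is an index of capacity $\mu$ such that: (1)~A query takes time at most $A(L+E)+c\alpha\sqrt\gamma\,L$. (2)~Initialization and all insertions take time $\mu B^{\beta'+c}$. (3)~The space is $\mu^{3/2}B^{\beta'+c}$. Here $c$ is an absolute constant, and $A$ depends only on $\beta$ and $\gamma$.
\end{lemma}

\subsection{Structure}
\paragraph{Parameters.} Fix an absolute integer $c_1\ge1$ for which the wide index has amortized insertion time at most $B^{c_1}$ and space at most $B^{k^{c_1}}$, and the dictionary of Claim~\ref{cl:mod}(3) costs at most $B^{c_1}$ per key. Let $\eps=1/(2c_1)$. Let $\ell_0$ be the least integer with
\[
2^{\ell_0}\ge3\beta\qquad\text{and}\qquad2^{\ell_0/2}\ge4(5c_1)^{c_1}.
\]
Write $\mu=2^s$. The remaining parameters are in Table~\ref{tbl}. A class $t\in\{0,\dots,P\}$ is \emph{early} if $\ell_t\le\gamma L$ and $s_t\ge2\beta b$, and \emph{late} otherwise.

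\begin{table}[ht]
\centering
\begin{tabular}{|c|l|l|}
\hline
symbol & value & role\\
\hline\hline
$\ell_t$ & $\lceil(1+\eps)\ell_{t-1}\rceil$ for $t\ge1$ & scale of class $t$\\
$s_t$ & $\lceil s/2^{\ell_t}\rceil$ & exponent of its threshold\\
$P$ & least $t$ with $s_t\le b$ & last class\\
$\theta_t$ & $2^{s_t}$ for $t<P$, and $\theta_P=1$ & weight threshold\\
$b_t$ & $\max\{b,\lceil s_t/c_1\rceil\}$ & exponent of its budget\\
$D_t$ & least power of two $\ge\sqrt{L\ell_t}$ if $t$ is early, else $L$ & period of its tests\\
\hline
\end{tabular}
\caption{Parameters of the cell index.}\label{tbl}
\end{table}

If $P\ge1$, then $2^{\ell_{P-1}}<s/b\le k+1\le2^L$, and so $\ell_P\le2L$. Hence $O(1+\log(1/\gamma))$ classes have $\ell_t>\gamma L$. Also, $O(1+\log\beta)$ classes have $s_t<2\beta b$. The number of late classes is thus bounded in terms of $\beta$ and $\gamma$.

The early classes come first, so $D_t$ divides $D_{t+1}$ and $L$. For $t\ge1$ we have $\ell_t\le2D_t$. Since the $\ell_t$ grow geometrically,
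\begin{equation}\label{eq:geo}
\sum_{t\text{ early}}\sqrt{L\ell_t}=O(\sqrt\gamma\,L),
\end{equation}
with an absolute constant.

\paragraph{Classes.} We keep a trie for the stored set $S$, and subsets $S_0\subseteq\dots\subseteq S_P=S$. When inserting $y$ raises the weight of some node to exactly $\theta_t$, we add $y$ to $S_t,\dots,S_P$. At most $(r+1)\mu/\theta_t$ nodes ever reach weight $\theta_t$. Therefore $|S_t|$ never exceeds
\[
n_t=\min\{\mu,\ (t+1)(r+1)\mu/\theta_t\}.
\]
Each node stores its \emph{class}, the least $t$ such that a string of $S_t$ extends it. A node of class $t\ge1$ has weight less than $\theta_{t-1}$.

\paragraph{Prefix Dictionaries.} For $t=0$ and for every early $t\ge1$, we keep one dictionary of capacity $n_t$ per prefix length. These map the prefixes of strings in $S_t$ to their nodes.

For $t=0$ we use Claim~\ref{cl:mod}(3) with budget $2^{b_0}$. The height is at most $c_12^{\ell_0}$, so the lookup time depends only on $\beta$.

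For early $t\ge1$ we use Theorem~\ref{thm:dict} with budget $2^{\lfloor s_t/\beta\rfloor}\ge B$. The height is at most $3\beta2^{\ell_t}\le2^{2\ell_t}\le2^{2\gamma L}$, so Assumption~\ref{ass} applies. The lookup time is at most $2\alpha\ell_t$, and the cost is at most $n_t\theta_t$.

\paragraph{Wide Indexes.} For a node $v$ and $0\le d\le L$, let $I_d(v)=[a,a+2^{L-d})$ be the interval that contains $|v|$ and in which $a$ is a multiple of $2^{L-d}$. For $t\ge1$ and each multiple $d<L$ of $D_t$, we keep a wide index $N(v,t,d)$ with capacity $\theta_{t-1}$ and budget $2^{b_t}$. It is created at its first insertion.

From each $y\in S_t$ that extends $v$, this index receives fields $a+1,\dots,\min\{r,a+2^{L-d}\}$, cut into blocks of $2^{L-d-D_t}$ fields. An incomplete last block is dropped, and each of the at most $2^{D_t}$ blocks counts as one field. We stop updating the index when the weight of $v$ reaches $\theta_{t-1}$. It is thus up to date whenever $v$ has class $t$.

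\begin{claim}\label{cl:small}
The index $N(v,t,d)$ has query time $O(D_t)$ and space at most $\sqrt\mu$.
\end{claim}
\begin{proof}
Put $\ell=\ell_{t-1}$. Since $s_{t-1}>b\ge1$, we have $b_t\le s_{t-1}\le2s/2^{\ell}$. Also $b_t\ge s/(c_12^{\ell_t})$ and $\ell_t\le(1+\eps)\ell+1$. The height is therefore at most $5c_12^{\eps\ell}$, and a query takes time $O(D_t+\ell)=O(D_t)$. The logarithm of the space is at most
\[
\frac{2s}{2^{\ell}}\bigl(5c_12^{\eps\ell}\bigr)^{c_1}=\frac{2s(5c_1)^{c_1}}{2^{\ell/2}}\le\frac s2.\qedhere
\]
\end{proof}

\subsection{Functionality}
An insertion updates the components as described. For a query $x$ to a nonempty set, let $p_t=\lcp(x,S_t)$. Then $p_0\le\dots\le p_P$, and we want $p_P$. The search keeps a node $v$ that is a prefix of $x$, and a \emph{precision} $d$. Initially $v$ is the root and $d=0$. Let $\lfloor d\rfloor_u$ denote $d$ rounded down to a multiple of $D_u$.

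\begin{invariant}\label{inv:search}
If $v$ has class $t$, then $D_t$ divides $d$, and $p_u\in I_{\lfloor d\rfloor_u}(v)$ for every $u\ge t$.
\end{invariant}

While $d<L$, we let $t$ be the class of $v$ and perform the following two steps.
\begin{enumerate}
\item \emph{Narrow.} Find the largest multiple $q$ of $2^{L-d-D_t}$ with $q\le p_t$. If $q>|v|$, set $v=x[q]$. Increase $d$ by $D_t$.
\item \emph{Test.} Let $e$ be the first integer to the right of $I_d(v)$. For $u=t+1,\dots,P$, as long as $D_u$ divides $d$, test whether $p_u\ge e$. At the first success, set $v=x[e]$, decrease $d$ by $D_u$, and stop testing.
\end{enumerate}
When an iteration ends with $d=L$, the invariant gives $p_P=|v|$. We return this number and the string stored at $v$.

For $t\ge1$, narrowing is one query to $N(v,t,d)$. This is correct because $p_t\in I_d(v)$ and a string that attains $p_t$ extends $v$. For $t=0$, it is a binary search with $D_0$ lookups in the prefix dictionaries.

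A test with $e>r$ fails at once. Otherwise, the test of an early class is one lookup in a prefix dictionary. A late class is tested only when $d=L$, and then $e=|v|+1$. So it suffices to make a child query and inspect the class of the child.

\subsection{Analysis: Proof of Lemma~\ref{lem:cell}}
\begin{claim}
Every iteration preserves Invariant~\ref{inv:search}. A successful test of class $u$ changes the class of $v$ to $u$, and nothing else changes it.
\end{claim}
\begin{proof}
Let $d$ be the precision after narrowing. The new node extends the old one and is a prefix of a string in $S_t$, so it has class $t$. We have $p_t\in I_d(v)$, and the intervals of precision at most $d-D_t$ are unchanged.

Suppose that no test succeeds, and let $u>t$. If $D_u$ does not divide $d$, then $\lfloor d\rfloor_u=\lfloor d-D_t\rfloor_u$, and the old guarantee for $p_u$ suffices. Otherwise $u$ was tested. Then $|v|\le p_u<e$, so $p_u\in I_d(v)$.

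Suppose that the first success is at $u$. Then $p_{u-1}<e\le p_u$, so $x[e]$ has class $u$. Put $d'=d-D_u=\lfloor d-D_t\rfloor_u$. The interval $I_{d'}(v)$ contains $|v|$ and $p_u$, and hence also $e$. Moving to $x[e]$ therefore changes no interval of precision at most $d'$. For $u'\ge u$ we have $\lfloor d'\rfloor_{u'}=\lfloor d-D_t\rfloor_{u'}$, so the old guarantees are the ones required at precision $d'$.
\end{proof}

\paragraph{Query Time.} The class of $v$ only increases, so each class succeeds at most once. By~\eqref{eq:geo} and the bound on the number of late classes, the precision decreases by $\sum_uD_u=O(L)$ in total, with a constant that depends on $\beta$ and $\gamma$. A narrowing step takes time proportional to the precision it gains. All narrowing steps together thus take $O(L)$ time.

Suppose that a test of class $u$ fails at precision $d_0$. A later success of a smaller class $u'$ at a precision $d>d_0$ resets the precision to $d-D_{u'}\ge d_0$, because $D_{u'}$ divides both $d$ and $d_0$. After a success of a class $u'\ge u$, class $u$ is never tested again. Hence class $u$ is tested at strictly increasing multiples of $D_u$, and at most $L/D_u$ times.

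In particular, each late class is tested at most once, in time $O(E)$. By~\eqref{eq:geo}, the early tests take time
\[
\sum_{u\text{ early}}\frac L{D_u}\cdot O(\alpha\ell_u)=O(\alpha)\sum_{u\text{ early}}\sqrt{L\ell_u}=O(\alpha\sqrt\gamma\,L),
\]
with an absolute constant. This proves~(1).

\paragraph{Insertion Time and Space.} A string of $S_t$ enters $B^{O(1)}$ dictionaries and wide indexes of class $t$. Each of them costs at most $\theta_tB^{O(1)}$ time per string, since $2^{c_1b_t}\le\theta_tB^{O(1)}$. Moreover, $n_t\theta_t\le\mu B^{O(1)}$ and $P\le w\le B$. None of these exponents depends on $\alpha$, $\beta$ or $\gamma$. Adding the cost of the trie gives~(2). There are $\mu B^{O(1)}$ wide indexes, so Claim~\ref{cl:small} gives~(3).\qed

\section{The Compact Index}\label{sec:compact}
We now reduce the space to near-linear.

\begin{lemma}\label{lem:compact}
Under Assumption~\ref{ass}, there is an index of capacity $n$ with cost $nB^{\beta'+c'}$ and query time at most $A'(L+E)+c\alpha\sqrt\gamma\,L$. Here $c,c'$ are absolute constants, and $A'$ depends only on $\beta$ and $\gamma$. The index includes a trie for its strings.
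\end{lemma}

\subsection{Structure}
Let $m_t=B^{2^t}$ for all $t\ge0$ with $B^{2^t}\le n$. There are $O(\log k)$ such values. We keep a trie for $S$ and a set of splitters $Z=\bigcup_tZ_t$. For every $t$ and every prefix length, a static dictionary (Claim~\ref{cl:mod}(2)) maps the prefixes of strings in $Z_t$ to their nodes.

Each cell is stored in its own cell index, whose capacity is the size of the cell rounded up to a power of two. The trie node of the cell's address points to this index. The cells are also kept in a balanced tree, ordered by size.

\subsection{Functionality}
\paragraph{Queries.} The static dictionaries test whether $\lcp(x,Z_t)\ge i$ in constant time. By Claim~\ref{cl:max}, we find $p=\lcp(x,Z)$ and the node $x[p]$ in $O(L)$ time. If $p=r$, or if a child query shows that $x[p+1]$ is not a node, the answer is $p$. Otherwise, the strings that extend $x[p+1]$ form a cell, and we query its index. This gives the query time in Lemma~\ref{lem:compact}.

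\paragraph{Insertions.} A new string is added to the trie and to its cell. The cell's index is rebuilt if its capacity must double. After every $\lceil n/m_t\rceil$ insertions we hold a \emph{$t$-checkpoint}. As long as some cell has at least $m_t$ strings, we split it, put its median in $Z_t$, release its index, and build indexes for the new cells. We then rebuild the dictionaries of $Z_t$.

\subsection{Analysis: Proof of Lemma~\ref{lem:compact}}
\begin{claim}\label{cl:total}
The sizes of all cells that are ever split sum to $O(n\log n)$.
\end{claim}
\begin{proof}
Consider the potential $\sum_C|C|\log|C|$ over all cells. An insertion raises it by $O(\log n)$. By Claim~\ref{cl:split}, splitting $C$ lowers it by at least $|C|$.
\end{proof}

The capacities of the successive indexes of one cell sum to a constant times its final size. By Claim~\ref{cl:total} and Lemma~\ref{lem:cell}, all cell indexes take time $nB^{\beta'+O(1)}$. The claim also gives $|Z_t|=O(n\log n/m_t)$. The dictionaries of $Z_t$ are rebuilt at most $m_t$ times, which takes $nB^{O(1)}$ time and space in total. It remains to bound the space of the cell indexes.

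\begin{claim}
At all times, $\sum_C|C|^{3/2}=O(nB)$.
\end{claim}
\begin{proof}
The cells of size less than $2B$ contribute at most $n\sqrt{2B}$. Every other cell $C$ satisfies $2m_t\le|C|<2m_t^2$ for some $t$. Cells are never merged. So the strings of $C$ that were present at the last completed $t$-checkpoint were then in one cell, and there are fewer than $m_t$ of them. (If there has been no such checkpoint, there are none.) At least half of $C$ thus comes from the last $\lceil n/m_t\rceil$ insertions. The cells in this size range have total size at most $4n/m_t$, and they contribute at most $(4n/m_t)\sqrt2\,m_t\le6n$. There are at most $B$ ranges.
\end{proof}

Consequently $O(nB/\mu^{3/2})$ cells have capacity $\mu$ at any time. For each power of two $\mu$ we reserve that many memory regions, rounded down, of $\mu^{3/2}B^{\beta'+c}$ words each. We reuse them through a free list. The total space is $nB^{\beta'+O(1)}$.\qed

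\subsection{Analysis: Proofs of Theorems~\ref{thm:dict} and~\ref{thm:index}}
\begin{proof}[Proof of Theorem~\ref{thm:dict}]
Let $b'$ be the largest power of two that is at most $b$. We first reduce the dictionary to an index of capacity $2n$ for strings of $O(k^3)$ fields of $b'$ bits.

Apply Lemma~\ref{lem:reduce} with $\Delta=1$, $\rho=B$ and $h=k$. Let $g$ be the least multiple of $b'$ with $g\ge8kb$. Level $j$ takes a modulus $M_j\le2^g$ from Claim~\ref{cl:mod}(1), initially $1$, and uses $H_j=\varphi_{M_j}$. Its retriever is a static dictionary. All rebuilds cost $nB^{O(1)}$.

To evaluate a fingerprint, compute $X=x\bmod M_1\cdots M_k$. Then $X<2^{kg}$ and $\varphi_{M_j}(X)=\varphi_{M_j}(x)$. With $e=(k+2)g$, we keep the numbers $\lceil2^e/M_j\rceil$ side by side in $k$ slots of $kg+e$ bits. By Claim~\ref{cl:word}(1), one multiplication by $X$ and one mask yield all hash values. The stamps go into the lowest $g$ bits of the slots. The fingerprint has $O(k^3b)$ bits, and we cut it into fields of $b'$ bits. A common prefix measured in these fields determines the common prefix measured in slots.

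This works in constant time if the fingerprint fits in a word. If it does not, then $w=O(k^3b)$. In that case we cut the keys themselves into fields of $b'$ bits and store them directly in the index.

For such short fields, a trie can give every node an array of at most $B$ children. So Assumption~\ref{ass}(2) holds with absolute constants $\beta'$ and $E$. Also $L\le c_2\log k$ for an absolute constant $c_2$. We now fix the remaining constants in order.
\begin{enumerate}
\item With the index of Lemma~\ref{lem:compact}, the dictionary has cost $nB^{O(1)}$, and the exponent does not depend on $\alpha$, $\beta$ or $\gamma$. Let $\beta$ be this exponent.
\item Choose $\gamma$ so that $2\gamma c_2<1$ and $c\,c_2\sqrt\gamma\le1/2$.
\item By Lemma~\ref{lem:compact}, the lookup time is at most $A''\log k+\frac12\alpha\log k$, where $A''$ depends only on $\beta$ and $\gamma$. Let $\alpha=2A''$.
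\end{enumerate}
Since $2^{2\gamma L}<k$, Assumption~\ref{ass}(1) concerns only heights smaller than $k$, and it is vacuous for $k=2$. The theorem follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Assumption~\ref{ass}(1) now holds for all heights. For fields of any length, a trie can answer child queries with one dictionary from Theorem~\ref{thm:dict} per prefix length. This gives Assumption~\ref{ass}(2) with $E=O(\log k)$ and $\beta'=O(1)$. Apply Lemma~\ref{lem:compact}.
\end{proof}

\section{Fast Insertions: Short and Medium Keys}\label{sec:short}
From now on the budget is $w$. Let $W=w^{O(1)}$, with $W\ge w$, bound the cost per string in Theorem~\ref{thm:index}. A fusion tree with $O(W)$ keys takes constant time per operation. We move a fusion tree to fresh memory whenever its size doubles, so the memory it ever occupies is linear in its final size. Let $\lambda=\lceil\log n\rceil$, and assume that the capacity $n$ exceeds a suitable constant.

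\subsection{Short Keys}
For short keys it suffices to add buckets, as in Willard's y-fast tries~\cite{Wil}.

\begin{lemma}\label{lem:short}
Up to $n$ keys of $\ell\le w$ bits can be stored with their values in $O(n)$ words, with $O(\log\ell+\log\log n)$ time per predecessor or successor query. Initialization and all insertions take $O(n(\log\ell+\log\log n))$ time.
\end{lemma}
\begin{proof}
Keep the keys in a linked list of buckets of consecutive keys, each stored in a fusion tree. When a bucket reaches $2W$ keys, cut it into halves in $O(W)$ time, and call the first key of the upper half a \emph{boundary}. There are at most $n/W$ boundaries. We store them in the index of Theorem~\ref{thm:index} with one-bit fields, at total cost $O(n)$. If $n<2W$, no index is needed.

Each trie node of the index records the smallest and the largest boundary that extend it. This takes $O(w)$ time per boundary. If a query $x$ is not a boundary, all boundaries that extend its deepest node lie on one side of $x$. One of the two recorded boundaries is then adjacent to $x$ among the boundaries. This locates the bucket of $x$, and the answer lies in that bucket or a neighboring one.
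\end{proof}

\subsection{Medium Keys}
Assume that $\lambda^{11}\le w<n$. Let $r$ be the least power of two with $r\ge\lambda^6$, and let $f=2w/r$. Note that $f\ge\lambda^5$.

\begin{lemma}\label{lem:medium}
There is an incremental dictionary for $O(n)$ keys of $f$ bits with values of $O(\lambda)$ bits such that: (1)~A lookup takes $O(\log\log n)$ time. (2)~Initialization and all insertions take $O(n\log\log n)$ time. (3)~The space is $O(n)$ words.
\end{lemma}

It suffices to treat $n$ keys and use $O(1)$ copies of the structure.

\paragraph{Structure.} We apply Lemma~\ref{lem:reduce} with $\Delta=r$, $\rho=2$ and $h=\lambda$. The buffer is a fusion tree. A level is an array of records of $O(f)$ bits, packed so that $r$ records take $O(1)$ words.

A \emph{pass} either shifts such an array by some number of positions or applies one operation to all its records. The operation may be an addition, subtraction, comparison or conditional copy, or a mask, shift or multiplication by a common constant. On $m$ records, a pass takes $O(m/r+1)$ time. Batcher's network~\cite{Bat} sorts in $O(\lambda^2)$ passes (see~\cite{AH} for packed sorting). Prefix sums and prefix maxima take $O(\lambda)$ passes by doubling.

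In $O(\lambda^2)$ passes we can therefore remove duplicates. We can also count the pairs of records that agree in given components. To do so, we sort by these components and sum, over all records, the distance to the start of the record's run.

\paragraph{Hash Functions.} We repeatedly fold a key in half, as in Ru\v{z}i\'{c}'s signatures~\cite{Ruz}. Let $g=\lambda^2$. Cut a key into digits of $g$ bits, and pad their number to a power of two $2^d$, where $d\le\lambda$. Separating the even digits from the odd ones gives, in constant time, a vector $\hat x$ of $2^d$ slots of $2g$ bits with one digit in each.

A \emph{fold} with multiplier $a\in\{0,\dots,2\lambda-1\}$ replaces a vector by its lower half plus $a$ times its upper half. A \emph{form} is a sequence of $d$ folds. It is a linear function of $\hat x$ whose nonnegative coefficients sum to at most $(2\lambda)^\lambda\le2^g$, so no slot ever overflows. Each $H_j$ is a list of $2\lambda$ forms.

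\begin{claim}\label{cl:rebuild}
A level can be rebuilt from $m\ge r$ records, including its hash function and retriever, in $O(m/\lambda)$ time. A retrieval takes $O(\log\lambda)$ time.
\end{claim}
\begin{proof}
Concatenate the arrays and remove duplicates. Choose the forms one at a time, and the multipliers of a form one at a time. Call a pair of keys \emph{live} if the keys agree on all previous forms but their partially folded vectors differ. A live pair stops being live for at most one multiplier. We try all $2\lambda$ multipliers, count the live pairs for each, and take the best. At least a fraction $1-1/(2\lambda)$ of the live pairs stays live.

After $d\le\lambda$ folds, the form separates at least half of the pairs that agreed on all previous forms. There are fewer than $2^{2\lambda}$ pairs, so $2\lambda$ forms separate them all. We make $O(\lambda^3)$ counts and hence $O(\lambda^5)$ passes, which take $O(m/\lambda)$ time.

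For the retriever, sort the records by their hash values, which have $O(\lambda^3)$ bits. Insert every $\lambda^2$-th value, with its position, into the structure of Lemma~\ref{lem:short}. This takes $O(m/\lambda)$ time. A retrieval is a predecessor query followed by a binary search among $\lambda^2$ records.
\end{proof}

\begin{claim}\label{cl:eval}
A fingerprint has $O(\lambda^4)$ bits and can be evaluated in constant time.
\end{claim}
\begin{proof}
The coefficient vector of a form is built by $d$ doubling steps when the form is chosen. We keep the reversed coefficient vectors of all $2\lambda^2$ forms side by side, at a spacing of twice the length of $\hat x$. They take $O(\lambda^2f)=O(w)$ bits. One multiplication by $\hat x$ computes all the convolutions, with no carries between slots. The middle slot of each convolution holds the value of its form. The spacing is at least $\lambda^5>2\lambda^2\cdot3g$, so Claim~\ref{cl:word}(2) moves these values to spacing $3g$. The stamps go into the unused bits.
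\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:medium}]
Store $F$ in the structure of Lemma~\ref{lem:short}, with $\ell=O(\lambda^4)$. It serves as an index through predecessor and successor queries. By Lemma~\ref{lem:reduce} and Claims~\ref{cl:rebuild} and~\ref{cl:eval}, everything except the rebuilds takes $O(\log\lambda)$ time per operation, amortized for insertions. The rebuilds have total size $O(n\lambda)$, so they take $O(n)$ time. Each level has a fixed memory region, and the sizes of these regions form a geometric series with sum $O(n)$.
\end{proof}

\section{Fast Updates: Long Keys}\label{sec:long}
We keep the assumption $\lambda^{11}\le w<n$ and the value of $r$, and we view a $w$-bit key as a string of $r$ fields.

\subsection{Structure}
The keys are divided into splitters and cells. The splitters are stored, with their values, in the index of Theorem~\ref{thm:index} with capacity $\lfloor n/W\rfloor$. If $n<2W$, there will be no splitters, and a lone root node replaces the index. Each cell has fewer than $2W$ keys and is stored in a fusion tree.

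An address $x[p+1]$, where $p=\lcp(x,Z)$, is determined by the trie node $x[p]$ and by field $p+1$ of $x$. The location of this node and the field take $O(\lambda)+w/r\le f$ bits, so together they form a medium key. The dictionary of Lemma~\ref{lem:medium} maps it to the fusion tree of the cell.

\subsection{Functionality}
A lookup of $x$ queries the index for $p=\lcp(x,Z)$. If $p=r$, then $x$ is a splitter. Otherwise we form the medium key of its address, look it up, and search the fusion tree that we find, if any.

An insertion locates the cell in the same way, creates it if necessary, and adds the key. If the cell now has $2W$ keys, we split it. We insert its median into the index, distribute the other keys into new fusion trees, and insert the addresses of the new cells into the medium-key dictionary. The old address is now a prefix of a splitter. It is never looked up again and need not be deleted.

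\subsection{Analysis: Proof of Theorem~\ref{thm:main}}
\begin{claim}\label{cl:incr}
For all $w$ and $n$ there is an incremental dictionary of capacity $n$ with $O(\log\log n)$ lookup time, $O(n\log\log n)$ total time for initialization and insertions, and $O(n)$ space.
\end{claim}
\begin{proof}
If $w\ge n$, use a fusion tree. If $w<\lambda^{11}$, use Lemma~\ref{lem:short} with $\ell=w$. Otherwise use the structure above. A lookup takes $O(\log r+\log\log n)=O(\log\log n)$ time in the index, the same in the medium-key dictionary, and constant time in the fusion tree.

By Claim~\ref{cl:split}, a cell is created with at most $W$ keys, and it then grows only through insertions of new keys. So it receives at least $W$ insertions before it is split, and there are at most $n/W$ splits. The index therefore has cost $O(n)$. The splits move at most $2n$ keys in total, each in $O(\log\log n)$ amortized time. At most $3n$ addresses are ever created, and the final sizes of all fusion trees sum to $O(n)$. Lemma~\ref{lem:medium} now gives the bounds.
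\end{proof}

It remains to handle deletions and a changing $n$, which we do by global rebuilding. An epoch that starts with $m$ keys inserts them into a fresh dictionary from Claim~\ref{cl:incr} of capacity $2m+O(1)$. It lasts for $\lfloor m/2\rfloor+1$ updates. Each key points to a record that holds its value and a deletion flag. A deletion sets the flag, and a reinsertion clears it and stores the new value.

At the end of the epoch we copy out the unflagged keys and reuse the memory. Throughout the epoch $n+1=\Theta(m+1)$. So the space is $O(n)$, a lookup takes $O(\log\log n)$ time, and the work of the epoch amounts to $O(\log\log n)$ per update. This proves Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}
\bibitem{AHU} A.~V. Aho, J.~E. Hopcroft, and J.~D. Ullman. \emph{The Design and Analysis of Computer Algorithms}. Addison-Wesley, 1974.
\bibitem{AFK} M.~Ajtai, M.~L. Fredman, and J.~Koml\'os. Hash functions for priority queues. \emph{Information and Control}, 1984.
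\bibitem{AH} S.~Albers and T.~Hagerup. Improved parallel integer sorting without concurrent writing. \emph{Information and Computation}, 1997.
\bibitem{AHNR} A.~Andersson, T.~Hagerup, S.~Nilsson, and R.~Raman. Sorting in linear time? \emph{J. Comput. Syst. Sci.}, 1998.
\bibitem{AT} A.~Andersson and M.~Thorup. Dynamic ordered sets with exponential search trees. \emph{J. ACM}, 2007.
\bibitem{Bat} K.~E. Batcher. Sorting networks and their applications. In \emph{AFIPS Spring Joint Computer Conference}, 1968.
\bibitem{BF} P.~Beame and F.~E. Fich. Optimal bounds for the predecessor problem and related problems. \emph{J. Comput. Syst. Sci.}, 2002.
\bibitem{Bender} M.~A. Bender, M.~Farach-Colton, M.~Goswami, R.~Johnson, S.~McCauley, and S.~Singh. Bloom filters, adaptivity, and the dictionary problem. In \emph{FOCS}, 2018.
\bibitem{BS} J.~L. Bentley and J.~B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. \emph{J. Algorithms}, 1980.
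\bibitem{BE} I.~O. Bercea and G.~Even. Fully-dynamic space-efficient dictionaries and filters with constant number of memory accesses. arXiv:1911.05060, 2019.
\bibitem{DKM} M.~Dietzfelbinger, A.~Karlin, K.~Mehlhorn, F.~Meyer auf der Heide, H.~Rohnert, and R.~E. Tarjan. Dynamic perfect hashing: Upper and lower bounds. \emph{SIAM J. Comput.}, 1994.
\bibitem{FKS} M.~L. Fredman, J.~Koml\'os, and E.~Szemer\'edi. Storing a sparse table with $O(1)$ worst case access time. \emph{J. ACM}, 1984.
\bibitem{FW} M.~L. Fredman and D.~E. Willard. Surpassing the information theoretic bound with fusion trees. \emph{J. Comput. Syst. Sci.}, 1993.
\bibitem{Gao} F.~Gao, L.~J. Guibas, D.~G. Kirkpatrick, W.~T. Laaser, and J.~Saxe. Finding extrema with unary predicates. \emph{Algorithmica}, 1993.
\bibitem{HMP} T.~Hagerup, P.~B. Miltersen, and R.~Pagh. Deterministic dictionaries. \emph{J. Algorithms}, 41(1):69--85, 2001.
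\bibitem{HKKL} Y.~Hu, J.~Kuszmaul, W.~Kuszmaul, and J.~Liang. Nearly tight bounds for deterministic dynamic dictionaries. arXiv:2612.29784, 2026.
\bibitem{Pagh} R.~Pagh. A trade-off for worst-case efficient dictionaries. \emph{Nordic J. Computing}, 2000.
\bibitem{PT} M.~P\u{a}tra\c{s}cu and M.~Thorup. Dynamic integer sets with optimal rank, select, and predecessor search. In \emph{FOCS}, pages 166--175, 2014.
\bibitem{Ruz} M.~Ru\v{z}i\'{c}. Making deterministic signatures quickly. \emph{ACM Trans. Algorithms}, 2009.
\bibitem{Tho} M.~Thorup. Mihai P\u{a}tra\c{s}cu: Obituary and open problems. \emph{SIGACT News}, 2013.
\bibitem{Wil} D.~E. Willard. Log-logarithmic worst-case range queries are possible in space $\Theta(N)$. \emph{Inf. Process. Lett.}, 1983.
\bibitem{YZ} S.~Yingchareonthawornchai and G.~Zuzic. Constant-time dynamic dictionaries need randomness. arXiv:2612.15100, 2026.
\end{thebibliography}

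\appendix
\section{Proofs of the Tools}\label{sec:tools}

\begin{proof}[Proof of Claim~\ref{cl:mod}]
(1) The first $wB$ primes are at most $B^4$, and a nonzero difference of two words has fewer than $w$ prime factors. So for any set of pairs of distinct words, one of these primes separates all but a $1/B$ fraction. We choose such a prime repeatedly, each time for the pairs that the earlier primes did not separate. We find it by trying every prime and counting pairs by sorting. There are fewer than $B^{2k}$ pairs, so $2k$ rounds suffice. Let $M$ be the product of the chosen primes.

(2) The residues modulo $M$ have $O(\log(mB))$ bits. Pad their set with dummy keys to size $mB$, apply Fact~\ref{fact:hmp}, and store each word with its residue.

(3) Use $k$ levels with base $B$, each stored by~(2), and search all of them.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:word}]
(1) Distinct residues give distinct values because $2^g/M\ge1$. We have $X\lceil2^e/M\rceil/2^e=X/M+\delta$ with $0\le\delta<2^{-2g}$. The number $2^gX/M$ is a multiple of $1/M$, and $2^g\delta<1/M$. Hence $\lfloor2^g(X/M+\delta)\rfloor=\lfloor2^gX/M\rfloor$. The last $g$ bits of this integer are $\varphi_M(X)$.

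(2) Reduce $\sum_{i<R}a_i2^{fi}$ modulo $2^f-2^g$. The result is $\sum_{i<R}a_i2^{gi}$, because this number is congruent to the input and is less than $2^{Rg}\le2^f-2^g$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:max}]
Let $\lo$ be the largest threshold of a successful test so far, initially $0$. We keep a list of \emph{live} indices and a bound $\hi$ on their values, initially $2^L-1$. An index is discarded only when its value is known to be at most $\lo$. We stop when no index is live or $\hi\le\lo$. Until then we work in rounds.

Suppose that a round starts with $q'$ live indices and gap $G=\hi-\lo$. We build a stack of pairs $(t,U)$ with $a_t\le U$, above a sentinel whose bound is $\hi$. Each live $t$ is processed as follows.
\begin{enumerate}
\item While the top entry is not the sentinel and a test shows $a_t\ge U+1$ for its bound $U$, pop and discard it.
\item Let $U$ be the bound now on top, so that $a_t\le U$. If $U\le\lo$, discard $t$. Otherwise test whether $a_t\ge i$, where $i=\lceil(\lo+U)/2\rceil$. Push $(t,U)$ on success and $(t,i-1)$ on failure.
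\end{enumerate}
In both cases, the new entry exceeds $\lo$ by at most half as much as the entry below it did before the test. Since $\lo$ never decreases, the $j$-th entry above the sentinel satisfies $U_j-\lo\le G/2^j$. The bounds do not increase up the stack.

Suppose that $d\ge1$ entries remain at the end, and let $j=\lceil d/2\rceil$. Test whether any of the entries below entry $j$ has a value of at least $U_j+1$. If so, discard entries $j,\dots,d$. If not, set $\hi=U_j$.

The round takes $O(q')$ time. It either discards at least $q'/4$ indices or divides the gap by at least $2^{q'/4}$. The rounds of the first kind take $O(q)$ time in total, and so does the last round. All other rounds take $O(L)$ time in total.
\end{proof}

\end{document}
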